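# Vertex-reinforced random walk on $\mathbb Z^d$ has finite range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that linearly vertex-reinforced random walk almost surely visits only finitely many vertices on every triangle-free graph of bounded degree. This settles Volkov's localization conjecture for these graphs, and in particular for $\mathbb Z^d$ in every dimension.

## 1. Introduction

Let $G$ be a connected simple graph with degrees at most $\Delta$. Give its vertices initial weights $\omega_x$, with $0<\inf\omega_x\le\sup\omega_x<\infty$. The *vertex-reinforced random walk* (VRRW) of Pemantle [P] starts at a vertex $o$. At each step it moves to a neighbour chosen with probability proportional to its current weight, and the weight of that neighbour then increases by $1$.

Pemantle and Volkov [PV] proved that the range is almost surely finite on $\mathbb Z$, and Tarrès [T1] proved that exactly five sites are visited infinitely often. Volkov [V] proved that the range is finite with *positive probability* on graphs of bounded degree, and almost surely on *trees* of bounded degree. He conjectured that it is almost surely finite on every graph of bounded degree.

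Benaïm and Tarrès [BT] extended the positive-probability result, and Limic and Volkov [LV] described the almost sure behaviour on finite complete-like graphs. Almost sure localization on general bounded-degree graphs is known for reciprocally summable reinforcement; see [BRS, CT], and [CN] for the jump process. That condition excludes linear reinforcement. To my knowledge, the best previous result on $\mathbb Z^d$, for every $d\ge2$, is localization with positive probability.

**Theorem.** *If $G$ has bounded degree and no triangles, then VRRW on $G$ almost surely visits only finitely many vertices.*

The theorem covers $\mathbb Z^d$ and all other bipartite graphs of bounded degree. I do not prove the conjecture for graphs with triangles. Their absence is used only in Lemma 4.

### Method and credits

One step of the proof resembles the *domino principle* that Schapira [S] used for weakly reinforced walks on $\mathbb Z$: a large local time at one site forces a larger one at the next, with geometrically growing exponents.

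In our setting, a vertex can be used intensively only when its weight is comparable to those of its neighbours. A new vertex must therefore catch up with the vertices already in use, and this multiplies the logarithms of the weights by a constant factor. Lemma 5 sums this effect over all lines of dominoes at once.

A trapping estimate and a time-reversal inequality show that few lines of dominoes can start. An infinite range therefore forces extremely large weights (Proposition 6). We then show that such weights stop the walk (Proposition 7).

Continuous-time embeddings of reinforced walks go back to Rubin (see [D, T2]). The Gamma environment below comes from Kendall's representation of the Yule process, used for edge reinforcement in [ST]. The quadratic-form argument is modelled on fictitious play [MS, H]. The connection with replicator dynamics is due to [P, B, BT].

### Notation

We assume that $G$ is infinite. Let $A$ be its adjacency matrix and $N(x)$ the set of neighbours of $x$. For a vertex set $D$, let $\overline D$ be $D$ together with its neighbours. Unless stated otherwise, the constants $c,C>0$ depend only on $\Delta$ and the bounds on $\omega$, and may change from line to line.

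## 2. A Gamma environment and time reversal

Let $(W_x)$ be independent Gamma variables with shapes $\omega_x$ and rate $1$. Given $W$, let $Y$ start at $o$ and jump to each neighbour $y$ of its position at rate $r_y(t)$, where
$$
\ell_x(t)=\int_0^t\mathbf 1_{\{Y_s=x\}}\,ds,\qquad \Lambda=A\ell,\qquad r_y=W_ye^{\Lambda_y}.
$$
Let $Z_x(t)$ be $\omega_x$ plus the number of jumps into $x$ up to time $t$.

**Lemma 1.** *The process $Y$ does not explode, and its jump chain is the VRRW. Given the path up to a stopping time $\sigma$ that is $0$ or a jump time, the variables $r_x(\sigma)$ are independent Gamma variables with shapes $Z_x(\sigma)$ and rate $1$.*

*Proof.* As a function of $W$, the density of a path on $[0,t]$ is proportional to
$$\prod_x W_x^{Z_x(t)-\omega_x}\exp\big(-W_x(e^{\Lambda_x(t)}-1)\big).$$
Bayes' formula gives the conditional law of $r$. After averaging over $W$, the jump rate to a neighbour $y$ is therefore $Z_y(t)$. The total rate after $n$ jumps is at most $C+n$, which excludes explosion. ∎

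Let $\mathcal R_t$ be the set of vertices visited by time $t$, and put
$$
V_x=\log r_x,\qquad S_x=\sum_{y\sim x}r_y,\qquad \lambda_x=\log S_x,\qquad M=\max_x\Lambda_x .
$$
All of these are nondecreasing in time, and
$$M(t)\le t\le|\mathcal R_t|\,M(t).\tag{1}$$
**While the walk is at $x$, the value $V_x$ is constant and $\lambda_x$ increases at unit speed.**

Let $n_{xy}(t)$ count the jumps from $x$ to $y$. Given $W$, its compensator is $\Gamma_{xy}(t)=\int_0^t r_y\,d\ell_x$. The arrivals at $x$ have compensator $r_x-W_x$, and the departures have compensator
$$J_x(t)=\int_0^tS_x\,d\ell_x\le S_x(t).$$

If a counting process $n$ has continuous compensator $\Gamma$, then $\exp(\xi n-(e^\xi-1)\Gamma)$ is a supermartingale for every real $\xi$. Taking $\xi=\pm1$ gives
$$
\mathbb P\big(n\le2\Gamma+k\text{ and }\Gamma\le2n+2k\text{ at all times}\big)\ge1-2e^{-k}.\tag{2}
$$
Letting $\xi\to\infty$ is not needed for rare jumps: optional stopping of $n-\Gamma$ gives directly
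$$\mathbb P\big(n(t)\ge1\text{ and }\Gamma(t)\le\varepsilon\text{ for some }t\big)\le\varepsilon.\tag{3}$$

**Lemma 2.** *Almost surely, the following holds for all large integers $R$, with $K=(\log R)^3$. If $|\mathcal R_t|\le R$, $x\in\overline{\mathcal R_t}$ and $y\sim x$, then at time $t$*
$$R^{-C}\le W_x\le K,\qquad \Gamma_{xy}\le2n_{xy}+K,$$
$$\max(Z_x,J_x)\le K(1+r_x),\qquad r_x\le K\min(Z_x,\,1+S_x).$$

*Proof.* List the vertices in the order in which they enter $\overline{\mathcal R_t}$. When $x$ enters, $W_x$ still has its original conditional law, by Lemma 1. A union bound shows that the first $(\Delta+1)R$ vertices satisfy $R^{-C}\le W_x\le(\log R)^2$, except with probability $O(R^{-2})$.

Apply (2), with $k=(\log R)^2$, to the edges leaving each of the first $R$ visited vertices, starting from the first visit to that vertex. The failure probabilities are summable in $R$. The assertions follow by summing over edges, since the numbers of arrivals and departures at a vertex differ by at most one. ∎

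The next lemma compares the jumps from $u$ to $w$ with the compensator of the *opposite* jumps.

For each directed edge $(u,w)$, let $\varphi_{uw}(t,V)$ be a bounded measurable function that depends on $V$ only through its values on $\overline{\{w\}}$. For fixed $T$, put
$$
\Xi=\sum_{(u,w)}\left[\int_0^T\varphi_{uw}(t,V(t))\,dn_{uw}(t)-\int_0^T\big(e^{\varphi_{uw}(t,V(t))}-1\big)\,d\Gamma_{wu}(t)\right].
$$

**Lemma 3 (time reversal).** *Let $m\ge2$. Let $\Omega$ be the event that $|\mathcal R_T|\le R$ and $|V_x(t)|\le m$ for all $x\in\overline{\mathcal R_T}$ and $t\le T$. Then, for every $B$,*
$$\mathbb P(\Omega,\ \Xi>B)\le\exp(2m+CR\log m-B).$$

*Proof.* Fix a possible range $D$. Consider a path $x_0,\dots,x_n$ with range $D$ and jump times $t_1<\dots<t_n\le T$. Its density given $V(0)$ involves only the coordinates in $\overline D$, and equals
$$
p=\exp\Big(\sum_iV_{x_i}(t_i)-\int_0^TS_{Y_t}(t)\,dt\Big).
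$$

Define an auxiliary process started from $(x_n,V(T))$. While it is at $w$, the coordinates $V_u$ with $u\sim w$ *decrease* at unit speed. At its time $s$, it jumps from $w$ to $u$ at rate $\exp(V_u+\varphi_{uw}(T-s,V))$. The density of the reversed path for this process is
$$
p^*=\exp\Big(\Xi+\sum_iV_{x_{i-1}}(t_i)-\int_0^TS_{Y_t}(t)\,dt\Big).
$$
Since $V_x$ is constant during a stay at $x$, the sums telescope. On $\Omega$,
$$e^\Xi p=p^*\exp\big(V_{x_n}(T)-V_o(0)\big)\le e^{2m}p^*.$$

Each $V_x(0)$ has density at most $C$. For a fixed path, the map $V(0)\mapsto V(T)$ is a translation of $\mathbb R^{\overline D}$. For fixed $(x_n,V(T))$, the integral of $p^*$ over paths is at most $1$. Changing variables, we obtain
$$\mathbb E\big[e^\Xi;\ \Omega,\ \mathcal R_T=D\big]\le e^{2m}|D|\,(2Cm)^{|\overline D|}.$$
There are at most $C^R$ connected sets $D\ni o$ with $|D|\le R$, as one sees by walking around a spanning tree. Sum over $D$ and apply Markov's inequality. ∎

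## 3. Traps and dominoes

For an edge $xy$, let $B_j=B_j(xy)$ be the set of vertices within distance $j$ of $\{x,y\}$. Let $\sigma_{xy}$ be the hitting time of $B_1=N(x)\cup N(y)$.

**Lemma 4 (trap).** *Suppose $G$ has no triangles. There is a constant $C_1\ge1$ such that the following holds for all large $b$. Condition on the path up to $\sigma_{xy}<\infty$. If*
$$Z(\sigma_{xy})\le b\ \text{ on }B_2,\qquad Z(\sigma_{xy})\le e^b\ \text{ on }B_3,$$
*then with probability at least $b^{-C_1}$ the walk never leaves $B_2$ afterwards.*

*Proof.* With probability at least $cb^{-2}$, the walk reaches $x$ within two steps, staying in $B_1$. Restart the construction at that moment, using Lemma 1. The shapes of the new variables $W$ on $B_1$ lie between two positive constants.

Put $\eta=b^{-4}$, $U=B_1\setminus\{x,y\}$ and $O=B_2\setminus B_1$. With probability at least $b^{-C}$,
$$
W_x,W_y\in[1,2],\qquad W\in[\eta,2\eta]\text{ on }U,\qquad W\le2b\text{ on }O,\qquad W\le2e^b\text{ on }B_3\setminus B_2 .
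$$
Fix such an environment. Let $\zeta$ be the first time at which the walk has left $B_2$ or has spent total time $1$ in $O$. It suffices to show that $\mathbb P(\zeta=\infty)\ge1/2$.

By (2) and (3), there is an event of probability at least $3/4$ on which no $w\in U$ is visited while $r_w\le c$, and
$$J_z\le C(1+r_z),\qquad r_z\le W_z+C(1+S_z)\qquad(z\in B_2,\ t<\zeta).\tag{4}$$
We work on this event, at times $t<\zeta$.

Let $w\in N(x)\setminus\{y\}$. As there are no triangles, all neighbours of $w$ in $B_1$ belong to $N(y)$. Thus $\Lambda_w\le\Lambda_y+1$, and $r_w\le6\eta r_y$. Symmetrically, $r_w\le6\eta r_x$ for $w\in N(y)\setminus\{x\}$. Hence $S_x\le2r_y$ and $S_y\le2r_x$, so (4) gives
$$c\le r_x/r_y\le C.\tag{5}$$

It follows that $S_w\ge cr_w/\eta$ for $w\in U$. By (4), the time spent at $w$ while $r_w\in[k,2k]$ is at most $C\eta$, for any $k\ge c$. Since $r_w\le e^t$, we get
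$$\ell_w(t)\le C\eta(1+t)\qquad(w\in U).\tag{6}$$

By (5) and (6), $|\ell_x-\ell_y|\le C+C\eta t$, and therefore $\ell_x,\ell_y\ge t/3-C$. Every $z\in O$ has a neighbour in $B_1$ and is adjacent to neither $x$ nor $y$. Consequently
$$S_z\ge c\eta e^{t/3},\qquad r_z\le Cb\,e^{C\eta t}\qquad(z\in O).\tag{7}$$

By (6) and (7), the jumps from $B_1$ to $O$ before time $\zeta\wedge b^2$ have compensator at most $C/b$. By (3), we may exclude such jumps at a cost of $C/b$ in probability.

By (4) and (7), the time spent in $O$ during $[k,k+1]\cap[0,\zeta)$ is at most $Cb^5e^{-k/4}$. The total time in $O$ before $\zeta$ is thus at most $e^{-b^2/5}<1$. Finally, $r\le2e^{b+1}$ on $B_3\setminus B_2$, so the exits from $B_2$ up to $\zeta$ have compensator at most $Ce^{b-b^2/5}$. Another application of (3) finishes the proof. ∎

The domino lemma is deterministic. Fix $T$, call $\lambda_x$ the *level* of $x$, and define
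$$\ell_x^a=\int_0^T\mathbf 1_{\{\lambda_x(t)\le a\}}\,d\ell_x(t).$$
This is a $1$-Lipschitz function of $a$.

**Lemma 5 (dominoes).** *Let $\theta$ be larger than a suitable constant, let $K\le e^{\theta/4}$, and put $\alpha=(18\Delta)^2\theta$. Suppose that $W_x\le K$ and $J_x(t)\le K(1+r_x(t))$ for all $x\in\overline{\mathcal R_T}$ and $t\le T$. Call $x$ a* seed *if $\ell_x^\alpha\ge\theta$, and let $n_0$ be the number of seeds. Then*
$$\#\{z\in\mathcal R_T:V_z(T)\ge\alpha\}\le Cn_0\log(2+M(T)).$$

*Proof.* We order the local time by level instead of by time. Call a time spent at $x$ with $\lambda_x>\theta$ *effective* if $V_x\ge\lambda_x-\sqrt{\theta\lambda_x}$, and *ineffective* otherwise. Splitting according to $\lambda_x\in[k,k+1)$ and using the bound on $J_x$, the ineffective time at $x$ is at most
$$\sum_{k\in\{\theta,\theta+1,\dots\}}Ke^{-k}\big(1+e^{k+1-\sqrt{\theta k}}\big)\le CKe^{-\theta}\le1.$$

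For $a\ge\theta$, let $\hat\ell^a_x$ be the effective time spent at $x$ up to $T$ with $\lambda_x\le a$. Put
$$f_x(a)=(\hat\ell_x^a-\theta)^+,\qquad F(a)=\sum_xf_x(a),\qquad v_x=V_x(0)+\sum_{y\sim x}\ell_y^\theta .$$
We claim that, for $x\in\mathcal R_T$,
$$v_x+(Af(a))_x\le a\qquad\text{for all }a\ge\theta,\tag{8}$$
$$v_x+(Af(a))_x\ge a-4\Delta\sqrt{\theta a}\qquad\text{for }df_x\text{-almost every }a.\tag{9}$$

For (8), take the supremum of the times up to $T$ at which the walk is at some $y\sim x$ with $\lambda_y\le a$. At that time $V_x\le a$, so $V_x(0)+\sum_{y\sim x}\ell_y^a\le a$. If there are no such times, the same inequality follows from $V_x(0)\le\theta$. This proves (8), and also $v_x\le\theta$.

For (9), take an effective time $t$ at $x$ with $\lambda_x(t)=a$, and let $y\sim x$. Then $V_y(t)\le a$. The time spent at $y$ before $t$ with $\lambda_y>a+\theta$ is therefore at most $e^{-a-\theta}K(1+e^a)\le1$. The time with $a<\lambda_y\le a+\theta$ is at most $\theta$. Hence $\ell_y(t)\le\ell_y^\theta+f_y(a)+3\theta$. Summing over $y\sim x$ gives
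$$a-\sqrt{\theta a}\le V_x(t)\le v_x+(Af(a))_x+3\Delta\theta,$$
which proves (9).

Since $A$ is symmetric and $f(\theta)=0$, (8) gives
$$2\int_\theta^a(v+Af)\cdot df=v\cdot f(a)+f(a)\cdot\big(v+Af(a)\big)\le(\theta+a)F(a).$$
Let $\Phi(a)=\int_\theta^aF$. By (9), the left side is at least $2aF(a)-2\Phi(a)-8\Delta\sqrt{\theta a}\,F(a)$. Thus $(a-9\Delta\sqrt{\theta a})F(a)\le2\Phi(a)$, and for $a\ge\alpha$,
$$\Phi'(a)=F(a)\le\frac2a\Big(1+\sqrt{\alpha/a}\Big)\Phi(a).$$
As $\Phi(\alpha)\le n_0\alpha^2$, Gronwall's inequality yields $\Phi(a)\le e^4n_0a^2$. Therefore
$$F(a)\le4e^4n_0a\qquad(a\ge\alpha).$$

Suppose $f_x(\infty)>0$ and $x$ is not a seed. Then (9) holds at some level $a>\alpha$, and there $(Af(a))_x\ge a/2$. The number of vertices with such a level in $[k,2k]$, where $k\ge\alpha$, is at most $2\Delta F(2k)/k\le Cn_0$. All levels are at most $M(T)+\alpha$. So at most $Cn_0\log(2+M(T))$ vertices have $f_x(\infty)>0$.

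Finally, $V_z(T)\le\theta+\sum_{x\sim z}(f_x(\infty)+\theta+1)$. Every $z\in\mathcal R_T$ with $V_z(T)\ge\alpha$ is thus adjacent to one of these vertices. ∎

## 4. An infinite range forces very large weights

**Proposition 6.** *Suppose $G$ has no triangles. There is $\delta>0$ such that, almost surely on the event of infinite range,*
$$M(T)>|\mathcal R_T|^{1+\delta}\qquad\text{for all large integers }T.\tag{10}$$

*Proof.* Let $R$ run through the powers of $2$. Set
$$
\gamma=\frac1{32C_1},\qquad L=R^\gamma,\qquad b=R^{8\gamma},\qquad \alpha=\frac{\gamma\log R}{40},\qquad\theta=\frac{\alpha}{(18\Delta)^2},
$$
and $K=(\log R)^3$. Define the constant $\delta\in(0,\gamma)$ by $\theta=6\Delta\delta\log R$.

We show that almost surely, for large $R$, no integer $T$ satisfies
$$R/2<|\mathcal R_T|\le R,\qquad M(T)\le R^{1+\delta}.\tag{11}$$
We assume the conclusions of Lemma 2, and discard further events whose probabilities are summable over $R$. Suppose that $T$ satisfies (11). By (1), $T\le R^3$.

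**Step 1: there are few falls.** An *$h$-fall* is a jump from $u$ to $w$ at a time when
$$V_u\le h,\qquad V_w\le h,\qquad\lambda_w\ge5h.$$
For $h\in\{4\alpha,\,b/10\}$, let $\varphi_{uw}$ be $h$ times the indicator of these conditions. By the bound on $J_w$, the total term subtracted in $\Xi$ is at most
$$\Delta R\,e^{2h}e^{-5h}K(1+e^h)\le R.$$
Apply Lemma 3 with $m=2R^{1+\delta}$ and $B=4m$, and take a union bound over $T\le R^3$. For both values of $h$, we may assume that
$$\#\{h\text{-falls up to time }T\}\le9R^{1+\delta}/h.\tag{12}$$

**Step 2: there are few exposed edges.** Call an edge $xy$ *exposed* if $\sigma_{xy}<\infty$ and $Z(\sigma_{xy})\le L$ on $B_2(xy)$. We claim that
$$\#\{\text{exposed edges with }\sigma_{xy}\le T\}\le CR^{1-\gamma}.\tag{13}$$

First consider exposed edges with $Z(\sigma_{xy})\le e^b$ on $B_3$. Start a trial at each such time $\sigma_{xy}$, unless a trial is already running, and end it when the walk leaves $B_2(xy)$. Each trial accounts for at most $C$ edges. By Lemma 4, each trial has conditional probability at least $R^{-1/4}$ of never ending. Except with probability $O(e^{-R^{1/4}})$, there are therefore at most $CR^{1/2}$ edges of this kind.

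For each remaining exposed edge, some $w\in B_2$ has a neighbour of weight greater than $e^b$ at time $\sigma_{xy}$. The walk can reach $w$ in at most four steps, all starting in $B_1$. It does so with conditional probability at least $cL^{-4}$. Use a separate sequence of non-overlapping trials, each lasting four steps, and call this outcome a success. Again each trial accounts for at most $C$ edges.

By comparison with a binomial variable, we may discard the event that $\lceil R^{1-\gamma}\rceil$ trials take place and contain fewer than $cR^{1-5\gamma}$ successes. In a success, both ends of the jump into $w$ have weight at most $L+4$. If it occurs by time $T$, this jump is a $(b/10)$-fall, by Lemma 2. But (12) allows only $90R^{1+\delta-8\gamma}=o(R^{1-5\gamma})$ such falls. This proves (13).

Now suppose $\sigma_{xy}\le T$ and $xy$ is not exposed. The weights on $B_1$ are bounded at time $\sigma_{xy}$, so some visited $z\in B_2\setminus B_1$ has weight greater than $L$. By Lemma 2,
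$$V_z(t)\ge\log(L/K-1)\ge20\alpha\qquad\text{for all }t\ge\sigma_{xy}.\tag{14}$$

**Step 3: there are few seeds.** Consider the first $(\Delta+1)R$ vertices in the enumeration from Lemma 2. The expected number with $W<R^{-\delta}$ is at most $CR^{1-c}$. By Markov's inequality we may assume, after decreasing $c$, that there are at most $R^{1-c}$ of them.

Discard all seeds within distance $2$ of these vertices, and all seeds belonging to an exposed edge. By (13), this removes at most $CR^{1-c}$ seeds.

Let $x$ be a remaining seed, and let $t\le T$ be the time at which $\ell_x$ reaches $\theta$. Then $\lambda_x(t)\le\alpha$. Since $S_x\ge R^{-\delta}e^{\ell_x}$, we have $J_x(t)\ge R^{-\delta}(e^\theta-1)$. Lemma 2 gives $\Lambda_x(t)\ge\theta-2\delta\log R$. Hence some $y\sim x$ has $\ell_y(t)\ge4\delta\log R$.

As $V_y(t)\le\alpha$, the time spent at $y$ before $t$ with $\lambda_y>2\alpha$ is at most $Ke^{-2\alpha}(1+e^\alpha)\le1$. Therefore
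$$\ell_x^{2\alpha}\ge3\delta\log R,\qquad\ell_y^{2\alpha}\ge3\delta\log R.$$

The edge $xy$ is not exposed. Take $z$ as in (14), and a path $u\sim w\sim z$ with $u\in\{x,y\}$. Let $t'\le T$ be the time at which $\ell_u$ reaches $3\delta\log R$. Up to $t'$ we have $V_w\le\lambda_u\le2\alpha$, and $V_u\le4\alpha$ by Lemma 2. By (14), every jump from $u$ to $w$ up to $t'$ is a $4\alpha$-fall. Moreover,
$$\Gamma_{uw}(t')\ge W_w\big(e^{\ell_u(t')}-1\big)\ge R^{2\delta}-1.$$
By Lemma 2, there are at least $R^{2\delta}/4$ such jumps.

Each $u$ arises from at most $\Delta+1$ seeds, so (12) bounds the number of remaining seeds by $CR^{1-\delta}$. In total, $n_0\le CR^{1-c}$.

**Step 4: conclusion.** By (13) and (14), all but $CR^{1-\gamma}$ vertices of $\mathcal R_T$ lie within distance $3$ of a visited vertex $z$ with $V_z(T)\ge\alpha$. There are thus at least $cR$ such vertices $z$. Lemma 5 bounds their number by $CR^{1-c}\log R$, a contradiction for large $R$. ∎

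## 5. Very large weights stop the walk

The theorem follows from Proposition 6 and the next result.

**Proposition 7.** *On any graph of bounded degree, and for any $\delta>0$, the event that the range is infinite and (10) holds has probability zero.*

We first record a fact about replicator dynamics. Let $D$ be a finite graph with adjacency matrix $A_D$. For a probability vector $\pi$ on $D$, put
$$H=\pi\cdot A_D\pi\in[0,1],\qquad\mathcal V=\sum_x\pi_x\big((A_D\pi)_x-H\big)^2.$$
Along a solution of the replicator equation $\dot\pi_x=\pi_x((A_D\pi)_x-H)$,
$$\dot H=2\mathcal V,\qquad\|\dot\pi\|_1\le\sqrt{\mathcal V}.\tag{15}$$

**Lemma 8.** *There are $\varepsilon_0,c,C,k_0>0$, depending only on $D$, with the following property. If $H$ increases by at most $\varepsilon_0$ along a solution on $[\tau_1,\tau_2]$, and $k_0\le k\le(\tau_2-\tau_1)/2$, then $H$ increases by at most $Ck^{-1-c}$ on $[\tau_1+k,\tau_2-k]$.*

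*Proof.* The Łojasiewicz inequality [Ł] states that a real-analytic function $f$ satisfies $|f-f(p)|^\vartheta\le C|\nabla f|^2$ near any point $p$, for some $\vartheta\in(1,2)$.

Writing $\pi_x=u_x^2$ turns $H$ into a polynomial on the unit sphere, with squared gradient $16\mathcal V$. By compactness, its set $\mathcal C$ of critical values is finite, and $\operatorname{dist}(H,\mathcal C)^\vartheta\le C\mathcal V$ everywhere, for some $\vartheta\in(1,2)$.

At some time in $[\tau_1,\tau_2]$ we have $\mathcal V\le1/k_0$. For large $k_0$ and small $\varepsilon_0$, one critical value $H_*$ is therefore the nearest to $H$ throughout the interval. The function $y=H-H_*$ satisfies $\dot y\ge c|y|^\vartheta$. For $\tau\in[\tau_1+k,\tau_2-k]$, integrate this inequality backwards if $y(\tau)<0$, and forwards if $y(\tau)>0$. In both cases $|y(\tau)|\le Ck^{-1/(\vartheta-1)}$. ∎

*Proof of Proposition 7.* We work almost surely on the event in question. For large integers $T$, (10) and Lemma 2 give
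$$|\overline{\mathcal R_T}|\le T,\qquad|V_x-\Lambda_x|\le C\log T\quad(x\in\overline{\mathcal R_T}).\tag{16}$$
For an interval $I$, write $\ell_x(I)$, $n_{uw}(I)$ and $\Gamma_{uw}(I)$ for the increments over $I$.

**Step 1: approximate detailed balance.** We claim that for large $T$, all $u\sim w$, all intervals $I\subset[0,T]$ and all $\eta\in[e^{-T},1]$,
$$\Gamma_{uw}(I)\le e^\eta\,\Gamma_{wu}(I)+T^3/\eta.\tag{17}$$

For fixed $u,w,I,\eta$, apply Lemma 3 with $R=T$, $m=2T$, $B=T^2$, and $\varphi_{uw}=\eta\mathbf 1_I$, all other $\varphi$ being zero. Apply also the exponential supermartingale of $n_{uw}$ with $\xi=-\eta$. On (16), except with probability $e^{-T^2/2}$,
$$(1-e^{-\eta})\Gamma_{uw}(I)-T^2\le\eta\,n_{uw}(I)\le(e^\eta-1)\Gamma_{wu}(I)+T^2.$$
This gives (17) with $4T^2$ in place of $T^3$.

Take a union bound over edges within distance $T$ of $o$, over $\eta\in\{1,e^{-1},\dots,e^{-T}\}$, and over intervals with endpoints in $e^{-3T}\mathbb Z$. There are $e^{O(T)}$ choices. All relevant rates are at most $e^{2T}$, so rounding and Borel–Cantelli prove (17).

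Suppose $|I|\le\eta$ and $t\in I$, and put $p_x=\ell_x(I)/r_x(t)$. Each $V_x$ is $1$-Lipschitz in time, so (17) implies
$$p_u\le e^{3\eta}p_w+\frac{3T^3}{\eta\,r_u(t)r_w(t)}.\tag{18}$$

**Step 2: the walk stays near the largest weight.** We prove that for large $T$,
$$\int_0^T\exp\big(M(t)-\Lambda_{Y_t}(t)\big)\,dt\le\exp\big(C|\mathcal R_T|\log T\big).\tag{19}$$

For $x\in\overline{\mathcal R_t}$, let $\kappa_x(t)$ be the maximum, at time $t$, of
$$\min\big\{V_{x_0}+V_{x_1},\ \dots,\ V_{x_{j-1}}+V_{x_j},\ V_{x_j}\big\}$$
over self-avoiding paths $x=x_0,\dots,x_j$ in $\overline{\mathcal R_t}$, with $j\ge0$. It is nondecreasing in $t$, and $\kappa_w\ge\min(\kappa_u,V_u+V_w)$ for neighbours $u,w$.

Divide $[0,T]$ into intervals $I$ of length $\eta=1/T$. For $t\in I$, iterate (18) along an optimal path, using $p_{x_j}\le e^{-V_{x_j}(t)}$ at its end. This gives
$$\ell_x(I)\,e^{\kappa_x(t)-V_x(t)}\le CT^5.$$
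Summing over vertices and intervals,
$$\int_0^T\exp(\kappa_{Y_t}-V_{Y_t})\,dt\le CT^8.\tag{20}$$

Consider the jumps from $u$ to $w$ at times $t\le T$ with $V_u+V_w<\kappa_u(t-)-11\log T$. By (20), their total compensator is at most $CT^{-3}$. By (3) and Borel–Cantelli, there are none when $T$ is large. So every jump up to time $T$ satisfies
$$\kappa_w(t)\ge\kappa_u(t-)-11\log T.\tag{21}$$

Fix $t\in(0,T]$. Just before $M$ first reaches the value $M(t)$, there is a time $s$ at which the walk is adjacent to a vertex $y$ with $\Lambda_y(s)\ge M(t)-1$. By (16), $\kappa_{Y_s}(s)\ge M(t)-C\log T$.

List the vertices visited during $[s,t]$ in order of first appearance, and apply (21) to each first entrance. By the monotonicity of $\kappa$ in time,
$$\kappa_{Y_t}(t)\ge M(t)-C|\mathcal R_T|\log T.$$
Together with (16) and (20), this proves (19).

**Step 3: $M$ grows linearly.** By (1) and (10), $M(t)\ge c\sqrt t$ for large $t$. Thus (10) and (19) provide $\varepsilon\in(0,1)$ such that, for all large real $t$,
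$$\int_0^t\exp\big(M(s)-\Lambda_{Y_s}(s)\big)\,ds\le\exp\big(M(t)^{1-\varepsilon}\big).\tag{22}$$

By the symmetry of $A$,
$$2\int_0^t\Lambda_{Y_s}(s)\,ds=\ell(t)\cdot A\ell(t)\le tM(t).$$
Let $\Psi(t)=\int_0^tM$. Jensen's inequality and (22) give
$$2\Psi(t)\le tM(t)\big(1+Ct^{-\varepsilon/2}\big).$$
Hence $\frac{d}{dt}\log(\Psi(t)/t^2)\ge-Ct^{-1-\varepsilon/2}$. Since $\Psi(t)/t^2\le1/2$, this ratio converges to a positive limit. As $M$ is monotone, it follows that
$$M(t)/t\longrightarrow\mu\qquad\text{for some random }\mu\in(0,1].\tag{23}$$
From now on, constants may depend on $\mu$ and $\varepsilon$.

**Step 4: approximation by replicator dynamics.** For large $s$, put
$$l=\mu s/1000,\qquad t_j=s+jl\quad(0\le j\le10),\qquad P=\{x:\Lambda_x(s)\ge3\mu s/4\}.$$
Since $\sum_x\Lambda_x(s)\le\Delta s$, the size of $P$ is bounded. By (22) and (23), the time spent outside $P$ during $[t_0,t_{10}]$ is at most $e^{-\mu s/5}$.

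Let $D$ be a component of the subgraph induced by $P$, and let $\tau_D(t)$ be the time spent in $D$ during $[s,t]$. For $v\in\mathbb R^D$, put $\pi_x(v)=e^{v_x}/\sum_{y\in D}e^{v_y}$.

On $[t_0,t_{10}]$, all $x\in D$ satisfy
$$0.75\mu s-o(s)\le V_x\le1.01\mu s+o(s).$$
Apply (18) with $T=\lceil2s\rceil$ and $\eta=e^{-\mu s/10}$. Its error term, multiplied by any $r_x$ with $x\in D$, is at most $e^{-0.39\mu s+o(s)}\le\eta^2$. Since $D$ is connected and of bounded size,
$$\ell_x(I)=\pi_x(V(t)|_D)\,\tau_D(I)+O(\eta^2)\qquad(x\in D,\ t\in I,\ |I|\le\eta).$$
Summing over intervals gives
$$\ell_x(t)-\ell_x(s)=\int_s^t\pi_x(V|_D)\,d\tau_D+O(s\eta).$$

Let $v$ solve $\dot v=A_D\pi(v)$ with $v(0)=V(s)|_D$. This vector field is $2$-Lipschitz in the supremum norm, and $s^2\eta e^{20l}\to0$. By Gronwall's inequality, uniformly on $[t_0,t_{10}]$,
$$V(t)|_D=v(\tau_D(t))+o(1),\qquad\big(\ell(t)-\ell(s)\big)|_D=\int_0^{\tau_D(t)}\pi(v(\tau))\,d\tau+o(1).\tag{24}$$

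The curve $\pi(v(\tau))$ solves the replicator equation. Let $\pi_D(t)$, $H_D(t)$ and $m_D(t)$ be the values of $\pi(v)$, $H$ and $\log\sum_{x\in D}e^{v_x}$ at $\tau=\tau_D(t)$. Then $H_D$ is nondecreasing and
$$dm_D=H_D\,d\tau_D.\tag{25}$$

**Step 5: $\ell(t)/t$ converges in $\ell^1$.** Put $E=s^{1-\varepsilon/2}$. By (16) and (22), $m_D\le M+E$ on $[t_0,t_{10}]$, and
$$\int_0^{2s}\exp(M-V_{Y_t})\,dt\le e^E.$$

Let $d_D$ be the first time in $[t_0,t_{10}]$ at which $m_D\le M-2E$, or $\infty$ if there is none. After $d_D$, the clock $\tau_D$ gains less than $1$ up to $t_{10}$. Indeed, until it has gained $1$, (24) and (25) give $V\le M-2E+2$ on $D$. The last display then bounds its gain by $e^{2-E}$.

Before $d_D$ we have $|m_D-M|\le2E$. Thus (23) and (25) give $H_D(t)\ge\mu/2$ for $t_1\le t<d_D$. On $[t_1,t_{10}]$, define
$$g_D(t)=\begin{cases}1/H_D(t),&t<d_D,\\0,&t\ge d_D.\end{cases}$$
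This function is nonincreasing and takes values in $\{0\}\cup[1,2/\mu]$. For $t_1\le t<t'\le t_{10}$, (25) yields
$$
g_D(t')\big(M(t')-M(t)\big)-O(E)\le\tau_D(t')-\tau_D(t)\le g_D(t)\big(M(t')-M(t)\big)+O(E).\tag{26}
$$

Sum (26) over the components, first on $[t_1,t_2]$ and then on $[t_9,t_{10}]$. By (23),
$$\sum_Dg_D(t_2)\le1/\mu+o(1),\qquad\sum_Dg_D(t_9)\ge1/\mu-o(1).$$
Every $g_D$ therefore changes by $o(1)$ on $[t_2,t_9]$. So each component satisfies one of two alternatives:

- $d_D\le t_2$;
- $d_D>t_9$ and $H_D(t_9)-H_D(t_2)=o(1)$.

In the second case, (26) shows that $\tau_D$ gains at least $\mu l/2$ on each of $[t_2,t_3]$ and $[t_8,t_9]$. Only finitely many isomorphism types of $D$ occur, so Lemma 8 gives
$$H_D(t_8)-H_D(t_3)\le Cs^{-1-c}.$$
By (15) and Cauchy–Schwarz, $\pi_D$ varies by $O(s^{-c/2})$ on $[t_3,t_8]$.

Now (24) and (26) show that, in $\ell^1$, for $t_3\le t<t'\le t_8$,
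$$\ell(t')-\ell(t)=\big(M(t')-M(t)\big)\sum_Dg_D(t_3)\pi_D(t_3)+O(s^{1-c}).$$
The coordinates of the left side sum to $t'-t$. Normalizing the sum on the right gives a probability vector $q_s$ such that
$$\ell(t')-\ell(t)=(t'-t)q_s+O(s^{1-c})\qquad(t_3\le t<t'\le t_8).\tag{27}$$

For $s\le s'\le s+l$, the intervals $[t_3,t_8]$ belonging to $s$ and $s'$ overlap in length at least $3l$. Hence $\|q_s-q_{s'}\|_1\le Cs^{-c}$. Summing along a geometric sequence shows that $q_s$ converges in $\ell^1$ to a probability vector $q$. By (27), $\ell(t)/t\to q$ in $\ell^1$.

**Step 6: the range is finite.** Choose a finite set $Q$ with $q(Q^c)<\mu/2$. For large $t$, every $x\notin\overline Q$ has $\Lambda_x(t)\le\mu t/2$. By (22) and (23), the time spent outside $\overline Q$ during $[T-1,T]$ is at most $e^{-\mu T/3}$ for large $T$. The total time outside $\overline Q$ is therefore finite.

It follows that $\Lambda_y(t)$ is bounded, uniformly in $t$ and in the vertices $y$ at distance at least $3$ from $Q$. A jump to such a vertex must start outside $\overline Q$. By (16), these jumps have compensator $O(T^Ce^{-\mu T/3})$ on $[T-1,T]$, so their total compensator is finite.

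By (2), a counting process is almost surely finite on the event that its total compensator is finite. This holds simultaneously for the countably many choices of $Q$. The walk thus makes only finitely many jumps to vertices at distance at least $3$ from $Q$. Its range is finite, a contradiction. This proves Proposition 7, and with it the Theorem. ∎
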